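\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}

\title{Finite Orbits of the Torelli Group on Surface Group Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Torelli group of a surface of genus $g$ acts on the conjugacy classes of representations of the surface group into $\GL_r(\CC)$.
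We classify the finite orbits when $g \ge 40r$: a representation has finite orbit exactly when it maps the commutator subgroup to a finite group.
We show that this fails in rank $g+2$, so the range is optimal up to the constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be an oriented surface of genus $g$ with $n \ge 0$ punctures, with fundamental group $\pi$ and pure mapping class group $\Mod(\Sigma)$.
The \emph{Torelli group} $\mathcal{I}(\Sigma)$ is the subgroup of $\Mod(\Sigma)$ acting trivially on $H_1(\Sigma;\ZZ)$.
Both groups act on the conjugacy classes of representations $\rho\colon \pi \to \GL_r(\CC)$.
We call $\rho$ \emph{MCG-finite} if its class has a finite $\Mod(\Sigma)$-orbit, and \emph{Torelli-finite} if its class has a finite $\mathcal{I}(\Sigma)$-orbit.
Representations with finite image have both properties, and all representations with abelian image have the second.

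MCG-finite representations have been studied extensively, because they describe the algebraic solutions of isomonodromy equations.
In rank two, Lisovyy-Tykhyy \cite{LT} treated the four-punctured sphere and Biswas-Gupta-Mj-Whang \cite{BGMW} treated surfaces of positive genus.
In higher rank there are examples with infinite image \cite{BKMS}, but Landesman-Litt \cite{LL} proved that the image is finite whenever $r<\sqrt{g+1}$, answering questions of Whang and Kisin.
For the Torelli group, the typical orbits of representations into compact groups are described by the ergodicity theorems of Funar-March\'e \cite{FunarMarche} and Bouilly \cite{Bouilly}.

To our knowledge, the finite orbits of the Torelli group have not been determined in any rank greater than two.
The method of \cite{LL} applies Hodge theory to the cover of moduli space defined by the stabilizer of $\rho$.
For a Torelli-finite representation this cover can have infinite degree, so it need not be algebraic.
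We determine the finite orbits in every rank, once the genus is a fixed multiple of the rank:

\begin{theorem}\label{thm:main}
Let $g \ge 40r$. A representation $\rho\colon\pi\to\GL_r(\CC)$ is Torelli-finite if and only if $\rho([\pi,\pi])$ is finite.
\end{theorem}

No semisimplicity is assumed. For irreducible representations the proof gives:

\begin{corollary}\label{cor:irreducible}
Let $g \ge 40r$. An irreducible representation of rank $r$ is Torelli-finite if and only if it is the product of a character $\pi\to\CC^\times$ and a representation with finite image.
\end{corollary}

An MCG-finite character has finite order \cite[Lemma 3.2]{BGMW}.
So for semisimple representations the corollary also yields the conclusion of Landesman-Litt throughout the range $g \ge 40r$.

The proof has four steps.
First, a set of $r\times r$ matrices has the same centralizer as some $2r-1$ of its members (Lemma \ref{lem:centralizer}).
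We use this to cut the handles of $\Sigma$ into seven blocks, each having the same centralizer as all of $\rho$ (Lemma \ref{lem:seven}).
Second, pushing some blocks around the others gives elements of the Torelli group, and these pushes are parametrized by an algebraic variety.
If two adjacent blocks generated an infinite group modulo the center, a Shafarevich morphism would produce a multisection over the space of pairs of points on a curve that avoids both points.
There is no such multisection (Lemma \ref{lem:multisection}).
Third, we glue the resulting finite groups and obtain an invariant Hermitian form (Proposition \ref{prop:structure}).
Last, we deduce rigidity, and pass from rigidity to integrality and finiteness as in \cite{LL} (Proposition \ref{prop:finite}).

The obstruction to multisections is the one found by Keel \cite[\S 3]{Keel} on the first-order neighborhood of the diagonal in the square of a curve.
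Shafarevich morphisms are also used to prove finiteness of monodromy in the recent preprint \cite{Wiegold}, which concerns representations of $\operatorname{Aut}(F_n)$.

We do not determine the best constant in Theorem \ref{thm:main}, but the genus does have to grow linearly with the rank:

\begin{theorem}\label{thm:sharp}
For all $g \ge 2$ and $n \ge 0$ there is a representation $\rho\colon\pi\to\GL_{g+2}(\CC)$ whose conjugacy class is fixed by $\mathcal{I}(\Sigma)$ and for which $\rho([\pi,\pi])$ is infinite.
\end{theorem}

Section \ref{sec:background} collects background on surface groups, centralizers and local systems.
In Section \ref{sec:classify} we prove Theorem \ref{thm:main} and Corollary \ref{cor:irreducible}, using one geometric statement about pushing subsurfaces.
That statement is proved in Section \ref{sec:pushing}.
Section \ref{sec:examples} contains examples, including the one that proves Theorem \ref{thm:sharp}.

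\section{Background}\label{sec:background}

We first list the changes of generators that we will use; see \cite{Primer} for general facts on mapping class groups.
We then prove the Centralizer Lemma and state three known theorems on local systems.

\subsection{Surface groups and handles}

Fix a base point $*\in\Sigma$ and the usual presentation
\[
\pi=\Big\langle a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_n \;\Big|\; [a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_n\Big\rangle,
\]
where $[a,b]=aba^{-1}b^{-1}$.
A \emph{standard system} is the image of this ordered list of generators under an orientation-preserving homeomorphism fixing $*$, which may permute the punctures.
The pairs $h=(a_i,b_i)$ of a standard system are its \emph{handles}, and we put $[h]=[a_i,b_i]$.
A \emph{block} is a set of consecutive handles.

The following moves change one handle or two consecutive terms of a system. In (M3) and (M4), $\xi=yx^{-1}y^{-1}$.
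\begin{align*}
(h,h')&\longmapsto (h',\ [h']^{-1}h[h']), \tag{M1}\\
(a,b)&\longmapsto (ab,\ b), \tag{M2}\\
((x,y),(a,b))&\longmapsto ((x,\ \xi ay),\ (\xi a\xi^{-1},\ ba^{-1}\xi^{-1})), \tag{M3}\\
((x,y),c_1)&\longmapsto ((x,\ \xi c_1y),\ \xi c_1\xi^{-1}), \tag{M4}\\
(c_j,c_{j+1})&\longmapsto (c_{j+1},\ c_{j+1}^{-1}c_jc_{j+1}). \tag{M5}
\end{align*}
Each move is an automorphism of the free group on the generators.
For (M3) and (M4) this follows because they fix $\xi a$ and $\xi c_1$ respectively.
Each move fixes the relator and permutes the conjugacy classes of the $c_j$.
By the Dehn-Nielsen-Baer theorem \cite[Chapter 5]{ZVC}, the moves and their inverses take standard systems to standard systems.

Using (M1) or its inverse, we can \emph{carry} a handle to the left or to the right.
The carried handle is unchanged, and each handle it passes is conjugated by a word in the carried handle.
Applying (M1)--(M3) inside a block does not change the subgroup that the block generates.

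\subsection{The Centralizer Lemma}

\begin{lemma}[Centralizer Lemma]\label{lem:centralizer}
Every set of complex $r\times r$ matrices has a subset with at most $2r-1$ elements and the same centralizer in $\End(\CC^r)$.
\end{lemma}

The proof is a rank argument of the kind used by Hrube\v{s} \cite{Hrubes} for anticommuting matrices.

\begin{proof}
By finite dimensionality there is a minimal finite subset $M_1,\dots,M_k$ with the same centralizer.
For each $i$, choose $X_i$ commuting with every $M_j$ except $M_i$.
Choose a nonzero row vector $u$ and a nonzero column vector $v$ such that $u(X_iM_i-M_iX_i)v\neq 0$ for all $i$.
In $\CC^{2r}$ we have
\[
\big(uX_i,\ (X_iv)^T\big)\begin{pmatrix} M_jv\\ -(uM_j)^T\end{pmatrix}=u(X_iM_j-M_jX_i)v,
\]
which is nonzero exactly when $i=j$.
So the $k$ row vectors on the left are linearly independent.
All of them annihilate the nonzero column vector obtained by replacing $M_j$ with the identity. Hence $k\le 2r-1$.
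\end{proof}

Given $\rho$, we write $G=\rho(\pi)$ and $Z(G)$ for the center of $G$.
We say that a matrix commutes with a subset of $\pi$ if it commutes with the image of that subset.

\begin{definition}[Full subset]
A subset of $\pi$ or of $G$ is \emph{full} if every matrix commuting with it commutes with $G$.
A connected subsurface of $\Sigma$ is \emph{full} if its fundamental group is.
\end{definition}

A conjugate of a full subset is full, so the second notion does not depend on a path to the base point.

\subsection{Local systems}

The first theorem that we quote is the existence of the reductive Shafarevich morphism.
It is due to Eyssidieux \cite{Eyssidieux}; see also \cite{CCE} and \cite{DY}.

\begin{theorem}\label{thm:shafarevich}
Let $Z$ be a smooth complex projective variety and $\eta$ a semisimple complex representation of $\pi_1(Z)$.
There is a morphism from $Z$ to a projective variety with the following property: an irreducible closed subvariety $T\subset Z$ is mapped to a point if and only if $\eta$ has finite image on the fundamental group of the normalization of $T$.
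\end{theorem}

The second is a special case of the integrality theorem of Klevdal-Patrikis \cite[Theorem 1.2]{KP}, which extends work of Esnault-Groechenig.
The vanishing assumed here implies their condition of cohomological rigidity, by \cite[\S 4]{KP}.

\begin{theorem}\label{thm:integrality}
Let $X$ be a smooth connected quasi-projective variety, and let $P\colon\pi_1(X)\to\PGL_r(\CC)$ be irreducible with quasi-unipotent local monodromy at infinity.
If $H^1(\pi_1(X),\mathfrak{sl}_r)=0$ for the adjoint action, then $P$ is conjugate to a homomorphism into $\PGL_r(\OO_L)$ for some number field $L$.
\end{theorem}

For the third, see Aramayona-Souto \cite[\S 2]{AS} and Bridson \cite{Bridson}.

\begin{theorem}\label{thm:twists}
Let $\Gamma$ be a finite index subgroup of the pure mapping class group of a surface of genus at least $3$.
In every finite-dimensional complex representation of $\Gamma$, the powers of Dehn twists that lie in $\Gamma$ act quasi-unipotently.
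\end{theorem}

\section{Classification of finite Torelli orbits}\label{sec:classify}

In Sections \ref{sec:copy} and \ref{sec:split} we produce a standard system with many full blocks.
In Section \ref{sec:glue} we combine information about these blocks to describe an indecomposable Torelli-finite representation.
Section \ref{sec:finite} shows that its irreducible factor is projectively finite, and Section \ref{sec:proof} completes the proof.
Throughout, $\rho$ has rank $r$ and $d=2r-1$.

\subsection{Copying a Handle}\label{sec:copy}

Two spare handles can be made to carry a copy of a third.

\begin{lemma}\label{lem:copy}
Let $(s,s',h)$ be three consecutive handles generating a subgroup $F$ of $\pi$.
Moves inside this block take it to a block $(t,t',h')$ with
\[
\langle s,s',t,t'\rangle=F=\langle s,s',h'\rangle .
\]
\end{lemma}

\begin{proof}
In (M3), the old handle $(x,y)$ and the new first handle generate a group containing $a$.
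The old handle $(x,y)$ and the new second handle generate a group containing both $a$ and $b$.

Write $h=(a,b)$. Apply (M3) to $(s',h)$, obtaining $(t_0,(a_0,b_0))$.
Carry $s$ to the right past $t_0$, which turns $t_0$ into $t=[s]t_0[s]^{-1}$.
Replace $(a_0,b_0)$ by $(a_0b_0,b_0)$ using (M2).
Then apply (M3) to $(s,(a_0b_0,b_0))$, obtaining $(t',h')$.

The group $\langle s,s',t,t'\rangle$ contains $a$ and $a_0b_0=\xi a\xi^{-1}ba^{-1}\xi^{-1}$, where $\xi\in\langle s'\rangle$. So it contains $b$.
The group $\langle s,s',h'\rangle$ contains $a_0$ and $b_0$, and therefore $a$ and $b$.
\end{proof}

\subsection{The Splitting Lemma}\label{sec:split}

\begin{lemma}[Splitting Lemma]\label{lem:split}
Consider a full block of $m\ge 5d$ handles, and let $e\in\{d,d+1\}$.
After moves inside the block, its first $e$ handles are full and so are its last $m-e$ handles.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:centralizer} three times.
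Carry a full set $U$ of $d$ handles to the left end of the block, and let $W$ be the block of the remaining handles.
Inside $W$, carry $d$ handles with the same centralizer as $W$ to the right end.
Among the first $3d$ handles of $W$, carry a set $P$ of $d$ handles with the same centralizer as these $3d$ to the left end of $W$.
The block now reads
\[
(U,\ P,\ s_1,s_1',\dots,s_d,s_d',\ Q),
\]
where $Q$ consists of $m-4d\ge d$ handles, and the following hold.
\begin{enumerate}
\item A matrix commuting with $P$ commutes with all $s_i$ and $s_i'$.
\item A matrix commuting with $Q$ commutes with $P$ and with all $s_i$ and $s_i'$.
\end{enumerate}
Carry $P$ and the $s_i,s_i'$ to the left, so as to obtain
\[
(P,\ s_1,s_1',h_1,\ \dots,\ s_d,s_d',h_d,\ Q).
\]
Each $h_i$ is a conjugate of the $i$th handle of $U$ by a word in $P$ and the $s_j,s_j'$.
Thus $P$, the $s_j,s_j'$ and the $h_j$ together form a full set.

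Apply Lemma \ref{lem:copy} to each triple, turning it into $(t_i,t_i',h_i')$.
Then carry the $t_i,t_i'$ to the left:
\[
(P,\ t_1,t_1',\dots,t_d,t_d',\ h_1'',\dots,h_d'',\ Q).
\]
Here $h_i''$ is a conjugate of $h_i'$ by a word in the $t_j,t_j'$ with $j>i$.

A matrix commuting with the first $3d$ handles commutes with the $s_i,s_i'$ by (1), and then with the $h_i$ by Lemma \ref{lem:copy}.
So the first $3d$ handles are full.

Now let $X$ commute with $Q$ and with all $h_i''$. By (2), it commutes with $P$ and the $s_i,s_i'$.
Suppose that $X$ commutes with $\langle s_j,s_j',h_j\rangle$ for every $j>i$.
Then it commutes with $h_i'$, and hence with $\langle s_i,s_i',h_i\rangle$ by Lemma \ref{lem:copy}.
By descending induction $X$ commutes with every $h_i$. So the last $m-3d$ handles are full.

Finally, use Lemma \ref{lem:centralizer} once more to carry a full set of $d$ handles from among the first $3d$ to the left end.
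Since $d\le e\le 3d$, this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:seven}
Let $g\ge 20r$, and suppose that the handles of a standard system form a full set.
After moves on the handles, they can be divided into full blocks $B_1,\dots,B_7$, in this order, such that each $B_i\cup B_{i+1}$ has an odd number of handles, at least $3$.
\end{lemma}

\begin{proof}
Split off $B_1,\dots,B_6$ one at a time by Lemma \ref{lem:split}, and let $B_7$ be what remains.
This is possible because at least $g-5(d+1)\ge 10r>5d$ handles remain before each splitting.
Let the sizes of the six blocks alternate between $d$ and $d+1$, with $|B_6|\equiv g \pmod 2$.
Their sum is odd, so $|B_7|\equiv g-1\pmod 2$.
All seven blocks are nonempty.
\end{proof}

\subsection{From Blocks to the Whole Group}\label{sec:glue}

In this subsection $V=\CC^r$ is an indecomposable $G$-module.
Let $A\subset\End(V)$ be the linear span of $G$, and let $N$ be the group of unipotent elements in the center of $A$.
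A matrix commuting with $G$ has only one eigenvalue, so $Z(G)\subset\CC^\times N$.

For a positive definite Hermitian form $\beta$ on $V$, let $L_\beta$ be the group of invertible elements of $A$ that multiply $\beta$ by a scalar.
Its elements are semisimple.
So $L_\beta N=L_\beta\times N$, and the projection to $L_\beta$ takes a matrix to its semisimple part.

\begin{definition}[Tame subgroup]
A subgroup $K\subset G$ is \emph{tame} if $K\subset L_\beta N$ for some $\beta$.
In that case $K_s$ denotes the group of semisimple parts of the elements of $K$.
\end{definition}

\begin{lemma}\label{lem:tame}
Let $V$ be indecomposable.
\begin{enumerate}
\item A subgroup of $G$ with finite image in $G/Z(G)$ is tame.
\item If $K$ is tame and $F\subset K$ is a full subgroup, then $F_s$ and $K_s$ span the same algebra. It has the form $\End(V_0)\otimes 1$ for a decomposition $V=V_0\otimes M$.
\item Two tame subgroups with a common full subgroup generate a tame subgroup.
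\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $K$ be the subgroup.
Then $K\CC^\times N/\CC^\times$ is a central extension of a finite group by $N$.
The logarithm identifies $N$ with a complex vector space, so the extension splits.
Thus $K\CC^\times N=L\times N$ with $L/\CC^\times$ finite.
Any positive definite form $\beta$ invariant under the finite group $L\cap\SL(V)$ satisfies $L\subset L_\beta$.

(2) The group $K_s$ acts semisimply, as one sees by taking orthogonal complements.
The projections onto its isotypic components lie in its span, so they commute with both $K_s$ and $N$.
Hence they commute with the full subgroup $K$, and so with $G$.
As $V$ is indecomposable, there is only one isotypic component.
So the span $B$ of $K_s$ is a simple algebra, of the stated form.
The same holds for the span $B'\subset B$ of $F_s$.

An element of $B$ commuting with $B'$ commutes with $F_s$ and $N$, hence with $F$, hence with $G$ and with all of $A$.
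It is therefore central in $B$, so it is a scalar. The double centralizer theorem gives $B'=B$.

(3) Let $K$ and $K'$ be tame and contain the full subgroup $F$.
By (2), the groups $K_s$ and $K'_s$ lie in the same algebra $\End(V_0)\otimes 1$, and $F_s$ acts irreducibly on $V_0$.
Each of $K_s$ and $K'_s$ preserves a positive definite form on $V_0$ up to scalars.
After rescaling the elements of $F_s$ to have determinant of absolute value one, they preserve both forms.
By Schur's lemma the two forms are proportional.
Let $\beta$ be the tensor product of one of them with any positive definite form on $M$. Then $K,K'\subset L_\beta N$.
\end{proof}

The next proof uses Corollary \ref{cor:blocks}, whose proof is independent of this section.
It says that if $\rho$ is Torelli-finite, then two adjacent blocks from Lemma \ref{lem:seven} generate a group with finite image in $G/Z(G)$.

\begin{proposition}\label{prop:structure}
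Let $g\ge 20r$, and let $\rho$ be indecomposable and Torelli-finite.
Then $\rho\cong\sigma\otimes\alpha$, where $\sigma$ is irreducible and preserves a positive definite Hermitian form up to scalars, and the image of $\alpha$ is abelian and unipotent.
\end{proposition}

\begin{proof}
Choose a standard system for which the centralizer of the handles has the least possible dimension.
By Lemma \ref{lem:centralizer} and (M1), we may assume that the first $g-1$ handles already have this centralizer.
Let $F\subset G$ be the image of the group they generate, and let $(x,y)$ be the last handle.

For each $j$, bring $c_j$ unchanged to the first position by (M5) and apply (M4).
This gives a standard system with the same first $g-1$ handles and with last handle $(x,\xi c_jy)$.
By minimality, a matrix commuting with $F$ commutes with $x$, $y$ and $\xi c_jy$, and so with $c_j$.
Hence $F$ is full.

Let $G_0,G_1,\dots,G_n$ be the images of the groups generated by the handles of the original system and of these $n$ new systems.
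They contain $F$, and together they generate $G$.
Apply Lemma \ref{lem:seven} to the system defining $G_j$.
By Corollary \ref{cor:blocks} and Lemma \ref{lem:tame}(1), each $\rho(\langle B_i,B_{i+1}\rangle)$ is tame.
Consecutive groups in this list share a full block, so $G_j$ is tame by repeated use of Lemma \ref{lem:tame}(3).
The same lemma, applied with $F$, now shows that $G$ is tame.

Write $V=V_0\otimes M$ as in Lemma \ref{lem:tame}(2).
Taking semisimple parts defines an irreducible representation $\sigma$ on $V_0$.
The group $N$ commutes with $\End(V_0)\otimes 1$, so taking unipotent parts defines a representation $\alpha$ on $M$.
These have the required properties.
\end{proof}

\subsection{From Unitary to Finite}\label{sec:finite}

\begin{proposition}\label{prop:finite}
Let $g\ge 40r$. An irreducible Torelli-finite representation $\sigma\colon\pi\to\SL_r(\CC)$ has finite image.
\end{proposition}

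\begin{proof}
We may assume $r\ge 2$.
By Proposition \ref{prop:structure}, every representation as in the statement is conjugate to a unitary one.

We first show that $\sigma$ is MCG-finite.
Let $m$ be the size of its Torelli orbit.
In the irreducible locus of the $\SL_r(\CC)$-character variety, let $\mathcal{F}$ be the set of points whose Torelli orbit has at most $m$ elements.
A point lies in $\mathcal F$ exactly when, among any $m+1$ elements of $\mathcal I(\Sigma)$, two agree on it. So $\mathcal F$ is Zariski closed in this locus.
For $\gamma\in\pi$, unitarity shows that the regular functions $\operatorname{tr}\gamma$ and $\operatorname{tr}\gamma^{-1}$ are complex conjugates of each other on $\mathcal F$.
Hence they are constant on each irreducible component of $\mathcal F$.
Trace functions separate points, so $\mathcal F$ is finite.
It is $\Mod(\Sigma)$-invariant because $\mathcal I(\Sigma)$ is normal. Thus $\sigma$ is MCG-finite.

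We now follow the strategy of \cite{LL} for unitary representations, with Proposition \ref{prop:structure} in place of their vanishing theorem.
Choose a finite index subgroup of $\Mod(\Sigma)$ that fixes the class of $\sigma$ and acts trivially on $H_1(\Sigma;\ZZ/3)$.
Let $\Gamma$ be its preimage in $\Mod(\Sigma,*)$.
Then $\Gamma=\pi_1(X)$ for a smooth quasi-projective finite cover $X$ of $\mathcal{M}_{g,n+1}$.
The group $\Gamma$ acts on $\pi$, and it contains $\pi$ as the normal subgroup of inner automorphisms.
By Schur's lemma, the matrices conjugating $\sigma$ to $\sigma\circ f$ for $f\in\Gamma$ define a homomorphism $P\colon\Gamma\to\PGL_r(\CC)$ that extends the projectivization of $\sigma$.
It is irreducible.
By stable reduction, every local monodromy of $X$ at infinity has a power that is a product of powers of commuting Dehn twists.
So $P$ has quasi-unipotent local monodromy, by Theorem \ref{thm:twists} applied to the adjoint representation.

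We claim that $H^1(\Gamma,\mathfrak{sl}_r)=0$.
Since $H^0(\pi,\mathfrak{sl}_r)=0$, restriction to $\pi$ is injective on this group.
Let $c$ be a cocycle on $\Gamma$, and consider
\[
\sigma_\varepsilon=(1+\varepsilon c)\sigma\colon\pi\to\SL_r(\CC[\varepsilon]/\varepsilon^2).
\]
For $f\in\Gamma$, let $X_f$ be a matrix lifting $(1+\varepsilon c(f))P(f)$.
The matrices $X_f\sigma_\varepsilon(\gamma)X_f^{-1}$ and $\sigma_\varepsilon(f(\gamma))$ agree up to a scalar, agree modulo $\varepsilon$, and have determinant one. So they are equal.
Therefore $\sigma_\varepsilon$, viewed as a complex representation of rank $2r$, is Torelli-finite.
It is the extension of $\sigma$ by itself with class $[c|_\pi]\in H^1(\pi,\mathfrak{gl}_r)$.

Suppose that this class is nonzero. Then $\sigma_\varepsilon$ is indecomposable.
As $g\ge 20\cdot 2r$, Proposition \ref{prop:structure} gives
\[
\sigma_\varepsilon\cong\sigma\otimes\begin{pmatrix}1&\chi\\0&1\end{pmatrix}
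\]
for a homomorphism $\chi\colon\pi\to\CC$.
Isomorphic nonsplit self-extensions of an irreducible representation have proportional classes, so $[c|_\pi]$ is a multiple of $[\chi\cdot\mathrm{id}]$.
This is impossible, because $c$ is traceless and $\mathfrak{gl}_r=\mathfrak{sl}_r\oplus\CC$. The claim follows.

By Theorem \ref{thm:integrality}, we may assume that $P(\Gamma)\subset\PGL_r(\OO_L)$.
Every embedding of $L$ in $\CC$ extends to an automorphism of $\CC$.
The corresponding conjugate of $\sigma$ is again irreducible and Torelli-finite, so it has bounded image.
Thus the entries of the adjoint matrices of $\sigma(\pi)$ are elements of $\OO_L$ that are bounded under every embedding.
There are finitely many such elements, so $\sigma(\pi)$ is finite.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:irreducible}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
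Suppose that $\rho([\pi,\pi])$ is finite.
If an automorphism $f$ of $\pi$ represents an element of $\mathcal I(\Sigma)$, then $\rho(f(\gamma))\in\rho([\pi,\pi])\rho(\gamma)$ for every $\gamma$.
This leaves finitely many possibilities for $\rho\circ f$ on the generators, so $\rho$ is Torelli-finite.

Conversely, let $\rho$ be Torelli-finite.
\begin{enumerate}
\item By the Krull-Schmidt theorem, the stabilizer of the class of $\rho$ permutes the classes of its indecomposable summands. These are therefore Torelli-finite, and we may assume that $\rho$ is indecomposable.
\item By Proposition \ref{prop:structure}, $\rho\cong\sigma\otimes\alpha$ with $\alpha$ trivial on $[\pi,\pi]$. The representation $\sigma$ is the only composition factor of $\rho$, so it is Torelli-finite.
\item Since $H_1(\Sigma;\ZZ)$ is free abelian, we can write $\sigma=\chi\otimes\sigma_0$ with $\chi$ a character and $\det\sigma_0=1$. The Torelli group fixes $\chi$, so $\sigma_0$ is Torelli-finite.
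\item By Proposition \ref{prop:finite}, $\sigma_0$ has finite image. Hence $\rho([\pi,\pi])\cong\sigma_0([\pi,\pi])$ is finite.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:irreducible}]
Steps (3) and (4) above write an irreducible Torelli-finite representation as a product of the stated kind.
Conversely, such a product has finite image on $[\pi,\pi]$, so it is Torelli-finite.
\end{proof}

\section{Results on pushing subsurfaces}\label{sec:pushing}

This section proves the statement about adjacent blocks used in Proposition \ref{prop:structure}.
It is where the finiteness of the Torelli orbit is converted into finiteness of monodromy, and it needs no bound on the rank.

\subsection{The Pushing Proposition}

\begin{proposition}[Pushing Proposition]\label{prop:push}
Let $\rho$ be Torelli-finite.
Let $S\subset\Sigma$ be a compact connected subsurface of odd genus $k\ge 3$ with four boundary circles.
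Suppose that these circles bound disjoint full subsurfaces $R_1,\dots,R_4$ that make up the rest of $\Sigma$, and that $R_1$ contains $*$ and all the punctures.
Then $\pi_1(S)$ has finite image in $G/Z(G)$.
\end{proposition}

\begin{corollary}\label{cor:blocks}
Let $\rho$ be Torelli-finite, and let the handles of a standard system be divided into full blocks $B_1,\dots,B_7$.
If $B_i\cup B_{i+1}$ has an odd number $k\ge3$ of handles, then it generates a group with finite image in $G/Z(G)$.
\end{corollary}

\begin{proof}
Each block is carried by a subsurface with one boundary circle, joined to $*$ by an arc.
The punctures lie in a disc, also joined to $*$ by an arc.
These pieces and arcs are disjoint except at $*$.
Of the five blocks other than $B_i$ and $B_{i+1}$, take three as $R_2,R_3,R_4$.
Let $R_1$ be a regular neighborhood of the other two, the punctured disc, and their three arcs.
The remaining surface $S$ has genus $k$ and four boundary circles.
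The arcs to $B_i$ and $B_{i+1}$ leave $R_1$ side by side, so $\langle B_i,B_{i+1}\rangle$ lies in a conjugate of $\pi_1(S)$.
Now apply Proposition \ref{prop:push}.
\end{proof}

The proof of the proposition rests on the following lemma, which is a version of Keel's argument in \cite[\S 3]{Keel}.
We write $\Conf_2(C)$ for the set of pairs $(p_1,p_2)$ of distinct points of $C$.
Curves satisfying the hypothesis exist in every genus at least two \cite{Zarhin}.

\begin{lemma}\label{lem:multisection}
Let $C$ be a smooth projective curve of genus $g_C\ge 2$ with $\End(\Jac C)=\ZZ$.
Then every nonempty closed algebraic hypersurface in $\Conf_2(C)\times C$ contains a point $(p_1,p_2,q)$ with $q\in\{p_1,p_2\}$.
\end{lemma}

\begin{proof}
Suppose not, and let $H$ be the closure of the hypersurface in $C^3$.
Put $\Delta_0=\{p_1=p_2\}$ and $\Delta_i=\{q=p_i\}$ for $i=1,2$.
Let $\Delta$ be the diagonal of $C^2$ and $\omega$ the canonical bundle of $C$.
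We first determine the class of $H$, and then use $H$ to construct a holomorphic connection on $\omega$.

The hypothesis on $C$ gives $\Pic(C^2)=\Pic(C)\oplus\Pic(C)\oplus\ZZ\Delta$.
By the theorem of the cube,
\[
\OO(H)\cong (A_1\boxtimes A_2\boxtimes M)\otimes\OO(m_0\Delta_0+m_1\Delta_1+m_2\Delta_2)
\]
for line bundles $A_1,A_2,M$ on $C$ and integers $m_i$.
By assumption, the restriction of $H$ to $\Delta_1\cong C^2$ is a multiple of $\Delta$.
Restricting the displayed formula shows that $A_2$ is trivial and $A_1\otimes M\cong\omega^{m_1}$.
In the same way, $A_1$ is trivial and $A_2\otimes M\cong\omega^{m_2}$.
Thus $m_1=m_2=m$ and $M\cong\omega^m$.
The divisor $H$ has degree $2g_Cm$ on the curves $\{(p_1,p_2)\}\times C$ with $p_1\neq p_2$.
It contains none of these curves and meets at least one, so $m>0$.

We therefore have a meromorphic section $s$ of $\OO\boxtimes\OO\boxtimes\omega^m$ with divisor $H-m_0\Delta_0-m\Delta_1-m\Delta_2$.
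Let $z$ be a local coordinate on $C$. For $p_1$ and $q$ in its domain, write
\[
s=F_z(p_1,p_2,q)\left(\frac{dz(q)}{z(q)-z(p_1)}\right)^{m}.
\]
The meromorphic function $F_z$ is holomorphic and nonzero wherever $q=p_1\ne p_2$. So
\[
\theta_z=\left.\frac{\partial\log F_z}{\partial z(q)}\right|_{q=p_1}dz(p_1)
\]
is meromorphic in $(p_1,p_2)$ and holomorphic away from $\Delta$.
If $w$ is another coordinate, then
\[
F_w=F_z\cdot\left(\frac{dz}{dw}(q)\,\frac{w(q)-w(p_1)}{z(q)-z(p_1)}\right)^m,
\]
and differentiating gives
\begin{equation}\label{eq:connection}
\theta_w=\theta_z+\frac m2\,d\log\frac{dz}{dw}.
\end{equation}

The last term is holomorphic, so the forms $\theta_z$ have a common polar part along $\Delta$.
If the pole has order $\nu\ge1$, its leading coefficient is a nonzero section of $(\omega\boxtimes\OO)(\nu\Delta)|_\Delta=\omega^{1-\nu}$. This forces $\nu=1$.
For fixed $p_1$, the coefficient of $\theta_z$ is thus a meromorphic function of $p_2\in C$ with at most one simple pole.
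Such a function is constant.
Hence each $\theta_z$ is a holomorphic one-form in $p_1$ alone.

Take a nonzero holomorphic one-form on $C$, written locally as $f_z\,dz$.
By \eqref{eq:connection}, the forms $\theta_z-\frac m2\,d\log f_z$ glue to a meromorphic one-form on $C$.
Its residues add up to $-m(g_C-1)\neq0$, contradicting the residue theorem.
\end{proof}

\subsection{Proof of the Pushing Proposition}

Cap the four boundary circles of $S$ with discs, each with a marked center, to obtain a closed surface $C$.
Fix a point $q$ in the interior of $S$.
Fix also a path $\delta$ from $*$ to $q$ that runs in $R_1$ until it enters $S$ and then stays in $S$.
Let $K$ be the image of $\delta\,\pi_1(S,q)\,\delta^{-1}$ in $G/Z(G)$.
We assume that $K$ is infinite and construct a hypersurface that contradicts Lemma \ref{lem:multisection}.

\medskip
\noindent\emph{Step 1: extending $\rho$ to a group of pushes.}
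Let $\Mod(S,q)$ be the mapping class group of $S$ fixing $\partial S$ and $q$ pointwise, and let $\PP$ be the kernel of $\Mod(S,q)\to\Mod(C)$.
Extend the elements of $\PP$ by the identity to $\Sigma$.
The boundary circles of $S$ are null-homologous in $\Sigma$, so $H_1(S;\ZZ)\to H_1(\Sigma;\ZZ)$ factors through $H_1(C;\ZZ)$.
The homology of $\Sigma$ is generated by that of $S$ and of the $R_j$. It follows that $\PP$ acts trivially on it.

Some finite index subgroup $\Lambda\subset\PP$ therefore preserves the conjugacy class of $\rho$.
For $f\in\Lambda$, a matrix conjugating $\rho$ to $\rho\circ f$ commutes with $\pi_1(R_1,*)$, which is full.
Hence $\rho\circ f=\rho$. Define
\[
\tau\colon\Lambda\to K,\qquad \tau(f)=\rho\big(\delta\cdot f(\delta)^{-1}\big)\bmod Z(G).
\]
This is a homomorphism, because
\[
\delta\cdot (ff')(\delta)^{-1}=\big(\delta\cdot f(\delta)^{-1}\big)\cdot f\big(\delta\cdot f'(\delta)^{-1}\big).
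\]
The maps that push $q$ around loops in $S$ act trivially on $\pi$. So they lie in $\Lambda$, and $\tau$ maps them onto $K$.

Call $f\in\PP$ \emph{negligible} if some positive power of $f$ lies in $\ker\tau$.
A product of commuting negligible elements is negligible. We claim:
\begin{itemize}
\item[($\ast$)] If $f\in\PP$ fixes the homotopy class of a path from some $R_j$ to $q$, then $f$ is negligible.
\end{itemize}
Indeed, after passing to a power we may assume $f\in\Lambda$.
Let $\epsilon$ be the fixed path and put $\mu=\delta\epsilon^{-1}$, so that $\delta\cdot f(\delta)^{-1}=\mu\cdot f(\mu)^{-1}$.
For every loop $\lambda$ in $R_j$ based at the end of $\mu$, we have $\rho(\mu\lambda\mu^{-1})=\rho(f(\mu)\lambda f(\mu)^{-1})$.
Thus $\rho(\mu\cdot f(\mu)^{-1})$ commutes with the full subgroup $\mu\,\pi_1(R_j)\,\mu^{-1}$.
It therefore lies in $Z(G)$, which proves ($\ast$).

In particular, the twist about a boundary circle of $S$ is negligible, since it fixes a path to $q$ from any other boundary circle.
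These four boundary twists are central in $\PP$.

\medskip
\noindent\emph{Step 2: a local system on a threefold.}
The group $G/Z(G)$ is linear, as it acts faithfully by conjugation on the span of $G$.
So $K$ is an infinite, finitely generated linear group.
It has a torsion-free finite index subgroup $K_0$ with a semisimple representation $\eta$ of infinite image.
To see this, take a torsion-free finite index subgroup by Selberg's lemma and semisimplify its linear representation.
If the result has finite image, its kernel is an infinite, finitely generated unipotent group.
In that case let $K_0$ be this kernel, and let $\eta$ be a surjection $K_0\to\ZZ$ followed by an embedding $\ZZ\to\CC^\times$.

Let $C_0$ be a curve of genus $(k+1)/2\ge2$ with $\End(\Jac C_0)=\ZZ$.
Identify $C$ with a connected unramified double cover of $C_0$, with deck involution $\iota$.
Let $Y^+\subset C^3$ be the preimage of $\Conf_2(C_0)\times C_0$.
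Let $Y\subset Y^+$ be the set of $(p_1,p_2,q)$ for which the five points
\[
p_1,\quad \iota p_1,\quad p_2,\quad \iota p_2,\quad q
\]
are distinct.
We choose the identification so that, at the base point of $Y$, these are the centers of the four caps and the point $q$ fixed above.

A loop in $Y$ is a pure braid of five points on $C$.
It determines an element of $\PP$ up to boundary twists, and we call these elements its \emph{lifts}.
If one lift is negligible, then all are.
The loops with a lift in $\tau^{-1}(K_0)$ form a finite index subgroup $\Pi\subset\pi_1(Y)$.
Since $K_0$ is torsion-free, every negligible element of $\tau^{-1}(K_0)$ lies in $\ker\tau$.
So $\tau$ induces a homomorphism
\[
\tau_0\colon\Pi\to K_0
\]
that is trivial on the loops with negligible lifts.
By Step 1, the loops in $\Pi$ that move only $q$ map onto $K_0$.

\medskip
\noindent\emph{Step 3: behavior at the boundary.}
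Let $Y'\to Y$ be the finite cover defined by $\Pi$, and let $Z^+$ be the normalization of $Y^+$ in $Y'$.
The complement $Y^+\setminus Y$ is a disjoint union of four smooth divisors.
So $Z^+$ is a smooth quasi-projective variety, finite over $Y^+$, and the components of $Z^+\setminus Y'$ are smooth.
Choose a smooth projective compactification $Z$ of $Z^+$ on which the map to $C^3$ is a morphism.

We claim that $\tau_0$ factors through $\pi_1(Z)$.
The kernel of $\pi_1(Y')\to\pi_1(Z)$ is normally generated by meridians of the divisors in $Z\setminus Y'$.
The image of a meridian in $Y$ bounds a small holomorphic disc in $C^3$ that meets $C^3\setminus Y$ only at its center.
Its monodromy is therefore a product of powers of Dehn twists about disjoint circles in $C$, each bounding a disc that contains a set of at least two marked points with a common limit.
Such a disc cannot contain both $p_1$ and $\iota p_1$, because $\iota$ has no fixed points.

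Take the circles inside $S$, and consider one of the discs.
If it contains $q$, then it also contains a cap, and we join that cap to $q$ inside the disc.
If it does not contain $q$, we join $q$ to a cap outside the disc, by a path outside the disc.
In both cases the twist about the circle is negligible by ($\ast$).
So the meridian has negligible lifts, and the claim follows.

Next let $D$ be a component of $Z^+\setminus Y'$.
A loop in $D$ can be pushed off $D$ to a nearby loop in $Y'$.
Along its image in $Y$, the point $q$ stays close to one of the other four points.
The short arcs joining the two points vary continuously, so the monodromy preserves an arc between them.
After correcting by a boundary twist, a lift fixes an arc from a boundary circle of $S$ to $q$.
By ($\ast$), $\tau_0$ is trivial on $\pi_1(D)$.

\medskip
\noindent\emph{Step 4: the hypersurface.}
The representation $\eta\circ\tau_0$ of $\pi_1(Z)$ is semisimple, because $\tau_0$ is onto $K_0$.
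Let $\varphi\colon Z\to\mathbb{P}^\ell$ be the morphism of Theorem \ref{thm:shafarevich}, followed by a projective embedding.
For each $D$ as above, $\pi_1(D)$ surjects onto the fundamental group of the normalization of the closure of $D$.
So $\varphi$ contracts $D$, and $\varphi(Z^+\setminus Y')$ is a finite set.

Let $T\subset Z^+$ be the irreducible projective curve through the base point along which only $q$ varies.
By Step 2, $\eta\circ\tau_0$ has infinite image on the fundamental group of its normalization. So $\varphi(T)$ is a curve.

Choose a hyperplane in $\mathbb{P}^\ell$ that misses $\varphi(Z^+\setminus Y')$.
It meets $\varphi(T)$, so its preimage in $Z^+$ is a nonempty closed hypersurface contained in $Y'$.
The map $Z^+\to\Conf_2(C_0)\times C_0$ is finite, and $Z^+\setminus Y'$ is exactly the preimage of the locus $q\in\{p_1,p_2\}$.
The image of our hypersurface is therefore a nonempty closed hypersurface that avoids this locus.
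This contradicts Lemma \ref{lem:multisection} and proves Proposition \ref{prop:push}. \qed

\section{Examples}\label{sec:examples}

We spell out the classification in rank two, and then show that it breaks down in rank $g+2$.

\subsection{Representations into \texorpdfstring{$\SL_2(\CC)$}{SL(2,C)}}

A finitely generated group with finite commutator subgroup has a center of finite index.
The center of a nonabelian subgroup of $\SL_2(\CC)$ lies in $\{\pm I\}$.
So for $g\ge80$, Theorem \ref{thm:main} says that a representation into $\SL_2(\CC)$ is Torelli-finite exactly when its image is finite or abelian.
In particular, a representation with infinite nonabelian image in the normalizer of the diagonal torus has an infinite Torelli orbit, although its image is virtually abelian.

\subsection{Heisenberg representations}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Index rows and columns by $0,\dots,g+1$, and let $E_{i,j}$ be the matrix units.
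The complex Heisenberg group $\mathcal H$ consists of the matrices
\[
I+\sum_{i=1}^g x_iE_{0,i}+\sum_{i=1}^g y_iE_{i,g+1}+zE_{0,g+1}.
\]
Its center is $I+\CC E_{0,g+1}$, and the commutator induces a nondegenerate alternating form on the quotient $\CC^{2g}$.
Choose nonzero integers $\lambda_1,\dots,\lambda_g$ with sum zero, and set
\[
\rho(a_i)=I+\lambda_iE_{0,i},\qquad \rho(b_i)=I+E_{i,g+1},\qquad \rho(c_j)=I.
\]
Then $\rho([a_i,b_i])=I+\lambda_iE_{0,g+1}$.
So $\rho$ is a representation of $\pi$, and $\rho([\pi,\pi])$ is infinite and central in $\mathcal H$.

Let $f$ be an automorphism of $\pi$ representing an element of $\mathcal I(\Sigma)$.
Then $\rho(f(\gamma))=\zeta(\gamma)\rho(\gamma)$ for a homomorphism $\zeta$ from $\pi$ to the center of $\mathcal H$.
Since $f(c_j)$ is conjugate to $c_j$, we have $\zeta(c_j)=I$.
The images of the $a_i$ and $b_i$ form a basis of $\CC^{2g}$.
By nondegeneracy there is an $X\in\mathcal H$ with $[X,\rho(\gamma)]=\zeta(\gamma)$ for every generator $\gamma$.
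Hence $\rho\circ f=X\rho X^{-1}$.
\end{proof}

Thus, for $g\ge2$, the least rank of a Torelli-finite representation with infinite image on $[\pi,\pi]$ is greater than $g/40$ and at most $g+2$.

\end{document}
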